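\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[in]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CRT}{\mathscr{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\convdist}{\stackrel{d}{\rightarrow}}

\title{The scaling limit of the optimal transport tree\\ of the complete graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the complete graph on $n$ vertices independent random costs. Give the vertices independent centred supplies of finite variance, conditioned to sum to zero. The cheapest flow that balances the supplies is carried by a spanning tree. We prove that this tree, with distances divided by $n^{1/2}$, converges in the Gromov--Hausdorff--Prokhorov sense to a multiple of the Brownian continuum random tree, for every bounded continuous supply density. We also prove that the optimal cost converges. Both limiting constants are explicit functionals of the ladder heights of the random walk whose steps are the supplies. For Laplace supplies they equal $2\sqrt2/3$ and $2\log 2$. The proofs rest on an exact solution: with exponential costs, the probability that a given tree is optimal is its number of linear extensions divided by $(n-1)!^2$, and the resulting generating function is given by a Wiener--Hopf factorisation.
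\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A brief history of optimal trees with random costs}

The \emph{transshipment problem}, or uncapacitated minimum-cost flow problem, is the basic linear program of network optimisation. One is given positive costs $c_e$ on the edges of the complete graph $K_n$, and real \emph{supplies} $b_1,\dots,b_n$ with sum zero. A negative supply is a demand. A \emph{flow} is an antisymmetric function $F$ on pairs of vertices with $\sum_w F(v,w)=b_v$ for every $v$. The task is to find
\[
W_n=\min_F\ \sum_{e\in E(K_n)}c_e\,|F(e)|.
\]
Equivalently, $W_n$ is the Wasserstein-1 distance between the positive and negative parts of $b$, for the shortest-path metric defined by the costs.

Call $b$ \emph{generic} if no proper non-empty set of vertices has total supply zero. Suppose that $b$ is generic and that the costs are independent with a density. Then the optimal flow is almost surely unique, and its support is a spanning tree $\TT_n$. We call $\TT_n$ the \emph{optimal transport tree}. Two classical trees are special cases. If only one supply is positive, $\TT_n$ is the tree of shortest paths from that vertex. If all costs are raised to a sufficiently large power, $\TT_n$ is the minimum spanning tree (MST), whatever the supplies.

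Much is known about the \emph{values} of optimisation problems on $K_n$ with random costs. Frieze \cite{Frieze} proved that the weight of the MST tends to $\zeta(3)$. Aldous \cite{AldousZeta} proved the limit $\zeta(2)$ that M\'ezard and Parisi \cite{MP} had predicted for the assignment problem, and exact formulae followed \cite{LW,NPS}. W\"astlund \cite{Wastlund} treated the travelling salesman problem.

Far less is known about the large-scale \emph{shape} of the optimum. For exponential costs the shortest-path tree is a random recursive tree, of logarithmic height \cite{HHM}. Aldous \cite{Aldous90} conjectured that the MST rescales to the Brownian continuum random tree (CRT). Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM} disproved this: distances in the MST have order $n^{1/3}$, and the limit is a different tree, of dimension three. They suggested that this might be the first scaling limit found for any problem in combinatorial optimisation. Their proof depends on the greedy algorithm, which couples the MST to the Erd\H{o}s--R\'enyi process.

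The transshipment problem has no such greedy solution. Its optimum depends on the values of the costs, and not only on their order. It also depends on the signs of sums of supplies over macroscopic sets of vertices. We show that the problem can nevertheless be solved exactly, and we find its scaling limit. The behaviour that Aldous conjectured for the MST turns out to hold for optimal transport.

\subsection{The main results}

We make two assumptions.
\begin{itemize}
\item[(A)] $\rho$ is a bounded continuous probability density on $\R$, with mean zero and finite variance $\sigma^2$. The supplies are i.i.d.\ with density $\rho$, conditioned to have sum zero.
\item[(B)] The costs are i.i.d.\ and independent of the supplies. They have a density on $(0,\infty)$ that is $1+O(t)$ as $t\downarrow0$.
\end{itemize}
Write $p_k=\rho^{*k}$. The conditioning in (A) means that $b_1=-b_2-\dots-b_n$ and that $(b_2,\dots,b_n)$ has density $\rho(b_1)\cdots\rho(b_n)/p_n(0)$, which is defined for all large $n$. For Gaussian $\rho$ it amounts to subtracting the sample mean. Assumption (B) covers uniform and exponential costs.

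The constants below involve the random walk with step density $\rho$. Let $H_1^+<H_2^+<\cdots$ be its strict ascending ladder heights, that is, its successive positive record values. Let $H_1^-<H_2^-<\cdots$ be the absolute values of the strict descending ladder heights of an \emph{independent} copy of the walk. For $f>0$ put
\[
J^\pm(f)=\min\{j\ge1:H_j^\pm\ge f\}.
\]

Let $T^n$ be the measured metric space obtained from $\TT_n$ by dividing graph distances by $n^{1/2}$ and giving each vertex mass $1/n$. Let $\CRT$ be the Brownian CRT \cite{AldousCRT}, coded by twice a normalised Brownian excursion.

\begin{theorem}\label{thm:main}
Under \textup{(A)} and \textup{(B)}, as $n\to\infty$,
\[
T^n\convdist\gamma\,\CRT
\]
in the Gromov--Hausdorff--Prokhorov topology, where the factor $\gamma$ multiplies distances and
\[
\gamma=\frac2\sigma\int_0^\infty\E\left[\binom{J^+(f)+J^-(f)}{J^+(f)}^{-1}\right]\dd f\in(0,\infty).
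\]
\end{theorem}

Our second result is the analogue for this problem of the $\zeta(3)$ and $\zeta(2)$ limits. Let $\mathrm B(\cdot,\cdot)$ denote the Beta function.

\begin{theorem}\label{thm:cost}
Under \textup{(A)} and \textup{(B)}, $W_n$ converges in probability to the finite constant
\[
\omega=\sum_{j\ge1}\frac1j\,\E\Big[H_j^+\,\mathrm B\big(j,J^-(H_j^+)\big)+H_j^-\,\mathrm B\big(j,J^+(H_j^-)\big)\Big].
\]
\end{theorem}

For $\rho(b)=\frac12e^{-|b|}$ these formulae give $\gamma=2\sqrt2/3$ and $\omega=2\log2$; see Section~\ref{sec:laplace}.

Both theorems start from an identity that holds for every $n$ and for deterministic supplies. If $b$ is generic, each spanning tree $t$ supports exactly one flow, and this flow is non-zero on every edge of $t$. Say that $t$ is \emph{consistent} with a total ordering of the vertices if its flow runs from the higher endpoint to the lower endpoint on every edge. The consistent orderings are thus the linear extensions of the oriented tree.

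\begin{theorem}\label{thm:exact}
Let $b$ be generic and let the costs be independent standard exponentials. For every spanning tree $t$,
\[
\Prob(\TT_n=t)=\frac{\#\{\text{orderings consistent with }t\}}{(n-1)!^2}.
\]
\end{theorem}

\subsection{An overview of the proof}

The ordering in Theorem~\ref{thm:exact} is that of the optimal dual potentials. In Section~\ref{sec:exact} we encode it by giving each vertex a position $x\in[0,1]$, and we average over the supplies. The tree then becomes a size-conditioned branching structure. The type of a vertex is its position together with the flow $f$ that it sends to its parent. The generating function satisfies a nonlinear equation in $(x,f)$, which the Wiener--Hopf factors of $\rho$ solve in closed form.

The type space is uncountable and non-compact. In Section~\ref{sec:blocks} we remove the types by cutting the tree at regeneration edges. The pieces, called \emph{blocks}, form an ordinary Galton--Watson tree. The main danger is that a single block might be macroscopic. To exclude this, we show that a large block has linearly many children, except with exponentially small probability. Here it matters that Theorem~\ref{thm:exact} holds for \emph{all} supplies. Together with the square-root singularity of the exact solution, this shows that the offspring law is critical with finite variance.

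Section~\ref{sec:conv} deduces convergence to a multiple of the CRT, using no moment of $\rho$ beyond the second. In Section~\ref{sec:const} we find $\gamma$ and $\omega$ by computing generating functions in two ways, once from the blocks and once from the exact solution.

\subsection{Related work}

Conditioning a random linear program on its optimal basis is an idea of Karp \cite{Karp} and of Dyer, Frieze and McDiarmid \cite{DFM}, who used it to bound expected costs. Theorem~\ref{thm:exact} is a short calculation in that spirit. Probabilistic work on transport includes the capacitated problem \cite{HZ} and Euclidean matching \cite{AKT}. We know of no earlier published scaling limit for the support of an optimal flow, nor of an earlier formula for $\omega$.

Several of our methods have precedents. The cutting procedure is the splitting construction of Athreya and Ney \cite{AN} and Nummelin \cite{Nummelin}, applied to a tree. Proposition~\ref{prop:pattern} is a pattern theorem in the sense of Kesten \cite{Kesten}. The reduction of a multitype tree to a single type is due to Miermont \cite{Miermont}, and was extended to countably many types by de Raph\'elis \cite{dR}. Laws of large numbers along ancestral lines are used in a similar way in \cite{CHK}.

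We do not settle the lattice problems for the MST itself. Its scaling limit is known for random cubic graphs \cite{AS} and for certain heavy-tailed random graphs \cite{BS}, and Bai, Gu and Peres \cite{BGP} have shown that the minimal spanning forest of $\Z^d$ is disconnected for $d\ge11$. Our method says nothing about the intermediate dimensions, since the exact solution uses the complete graph. We also leave open supplies in the domain of attraction of an $\alpha$-stable law, $1<\alpha<2$, for which we expect the limit to be the $\alpha$-stable tree.

\section{Trees, walks and types of convergence}

This section states the known results that we use. The letters $c$ and $C$ denote positive constants that may change from line to line. We write $\mu[\psi]$ for the integral of $\psi$ against a measure $\mu$.

\subsection{Convergence to the CRT}\label{sec:ghp}

We use the Gromov--Hausdorff--Prokhorov (GHP) distance of \cite[Section 2.1]{ABGM}. Let $\mathbf e$ be a normalised Brownian excursion, and put
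\[
d_{\mathbf e}(t,t')=2\Big(\mathbf e(t)+\mathbf e(t')-2\min_{[t\wedge t',\,t\vee t']}\mathbf e\Big).
\]
Then $\CRT$ is the quotient of $[0,1]$ by $\{d_{\mathbf e}=0\}$, equipped with the image of Lebesgue measure. Suppose that the vertices of a random tree are listed as $v_1,\dots,v_n$, and that $n^{-1/2}d(v_{\lceil nt\rceil},v_{\lceil nt'\rceil})$ converges in distribution to $\gamma d_{\mathbf e}(t,t')$ for the uniform norm. Then the rescaled tree converges to $\gamma\CRT$ in the GHP sense, because the parameter $t$ provides both a correspondence and a coupling.

For a vertex $u$ of a plane tree, let $|u|$ be its height. Let $\Lambda(u)$ be the number of children of strict ancestors of $u$ that come after $u$ in depth-first order. This is the value of the {\L}ukasiewicz walk at $u$.

\begin{theorem}[Broutin and Marckert \cite{BM}]\label{thm:BM}
Consider uniform plane trees with $k\to\infty$ vertices and a prescribed number of vertices of each out-degree. Suppose that the empirical out-degree distribution converges, together with its second moment, to a law of mean one and variance $\varsigma^2\in(0,\infty)$. Suppose also that the largest degree is $o(\sqrt k)$. If $u_1,\dots,u_k$ is the depth-first order, then for the uniform norm
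\[
k^{-1/2}\big(|u_{\lceil kt\rceil}|,\ \Lambda(u_{\lceil kt\rceil})\big)_{0<t\le1}\convdist\big(2\mathbf e/\varsigma,\ \varsigma\,\mathbf e\big).
\]
\end{theorem}

\subsection{Random walks}

Let $(S_k)$ be the random walk with step density $\rho$. The local limit theorem for bounded densities \cite[XV.5]{Feller} gives
\begin{equation}\label{eq:llt}
\|p_k\|_\infty\le Ck^{-1/2},\qquad \sigma\sqrt{2\pi k}\,p_k(f)\to1\quad\text{locally uniformly in }f.
\end{equation}
Let $\tau^+$ and $\tau^-$ be the first times at which $S_k>0$ and $S_k<0$, respectively. Put $\phi_z^\pm(\mathrm df)=\E[z^{\tau^\pm};S_{\tau^\pm}\in\mathrm df]$. Products of measures on $\R$ will always mean convolutions, with $1$ denoting the unit mass at zero. The Wiener--Hopf and Spitzer--Baxter identities \cite[XVIII.3]{Feller} are
\begin{equation}\label{eq:WH}
1-z\rho=(1-\phi_z^+)(1-\phi_z^-),\qquad
-\log(1-\phi_z^\pm)=\sum_{k\ge1}\frac{z^k}k\,p_k\,\ind_{\{\pm f>0\}}.
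\end{equation}

Finally, let $(X_k)$ be a random walk on $\Z^2$ whose step law is not supported on an affine line. Then, by \cite{Esseen},
\begin{equation}\label{eq:esseen}
\sup_{w\in\Z^2}\Prob(X_k=w)\le C/k.
\end{equation}

\section{The exact law of the optimal flow}\label{sec:exact}

\subsection{Dual potentials}

Fix generic supplies $b$. Written with one non-negative variable per oriented edge, the problem is a linear program whose extreme points are the flows supported on spanning trees. Costs are positive, so the set of optimal solutions is bounded. Distinct trees almost surely have distinct costs. The optimum is therefore almost surely unique and is a tree flow.

Given a spanning tree $t$, define \emph{potentials} $(u_v)$ by $u_1=0$ and by $u_v-u_w=c_{vw}$ whenever the flow on $t$ runs from $v$ to $w$. By complementary slackness, $t$ is optimal if and only if
\begin{equation}\label{eq:dual}
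|u_v-u_w|\le c_{vw}\quad\text{for every edge }vw\notin t.
\end{equation}
Let $\pi$ be the ordering of the vertices by the potentials of $\TT_n$. Let $\Delta_k$ be the gap between the $k$th and $(k+1)$st smallest potentials. The next proposition contains Theorem~\ref{thm:exact}.

\begin{proposition}\label{prop:exact}
For standard exponential costs, $(\TT_n,\pi)$ equals each consistent pair with probability $1/(n-1)!^2$. The gaps $\Delta_1,\dots,\Delta_{n-1}$ are independent of each other and of $(\TT_n,\pi)$, and $\Delta_k$ is exponential with rate $k(n-k)$.
\end{proposition}

\begin{proof}
Fix $t$. The map from $(c_e)_{e\in t}$ to $(u_2,\dots,u_n)$ is linear with determinant $\pm1$. Its image consists of the potentials that decrease along the flow. A tree edge $vw$ contributes the density $e^{-|u_v-u_w|}$. Each other edge satisfies \eqref{eq:dual} independently, with probability $e^{-|u_v-u_w|}$. On this image we therefore have
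\[
\Prob(\TT_n=t,\ u\in\mathrm du)=\exp\Big(-\sum_{v<w}|u_v-u_w|\Big)\dd u
=\exp\Big(-\sum_{k=1}^{n-1}k(n-k)\Delta_k\Big)\dd u .
\]
Within each ordering, the change of variables from $u$ to $\Delta\in(0,\infty)^{n-1}$ has determinant $\pm1$. Since $\prod_{k<n}k(n-k)=(n-1)!^2$, the result follows.
\end{proof}

In particular, there are exactly $(k-1)!^2$ consistent pairs on $k$ vertices, for any generic supplies. A vector of \emph{positions} $x\in[0,1]^k$ with distinct coordinates defines an ordering, so
\begin{equation}\label{eq:volume}
\sum_t\mathrm{Leb}\{x\in[0,1]^k:\ t\text{ is consistent with }x\}=\frac{(k-1)!}{k}.
\end{equation}
Consistency depends on $x$ only through its ordering. Hence, after normalising \eqref{eq:volume}, the \emph{set} of positions is distributed as that of $k$ independent uniform points.

\begin{lemma}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:cost} for standard exponential costs.
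\end{lemma}

\begin{proof}
Let $\eta_n=(\log n)^2/n$. For exponential costs, the range $\sum_k\Delta_k$ of the potentials has mean $O(n^{-1}\log n)$. It is therefore less than $\eta_n$ with probability tending to one. On this event, \eqref{eq:dual} shows that any other costs with the same truncations $c_e\wedge\eta_n$ have the same optimal tree and the same optimal value.

Under (B), the squared Hellinger distance between the law of $c_e\wedge\eta_n$ and its exponential counterpart is $O(\eta_n^3)$. Since $n^2\eta_n^3\to0$, the two truncated cost arrays can be coupled to agree with probability tending to one.
\end{proof}

From now on the costs are standard exponentials.

\subsection{Averaging over the supplies}

Consider a rooted tree whose vertices carry supplies $b_v$ and positions $x_v\in[0,1]$. Write $N$ for its number of vertices. Let $f_v$ be the total supply of $v$ and its descendants, and call $(x_v,f_v)$ the \emph{type} of $v$. The tree is \emph{consistent} if $f_v(x_v-x_w)>0$ whenever $w$ is the parent of $v$. We now allow the total supply to be any real number $f$, which we regard as leaving through the root.

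For $f\in\R$, define a measure $Q_f$ on such trees. On a given tree with vertex set $\{1,\dots,k\}$ and root $1$, it is
\begin{equation}\label{eq:Q}
\frac1{(k-1)!}\,\ind_{\{\text{consistent}\}}\prod_{v=1}^k\rho(b_v)\ \prod_{v=2}^k\mathrm db_v\ \prod_{v=1}^k\mathrm dx_v,
\qquad b_1=f-b_2-\dots-b_k.
\end{equation}
We only integrate functions that ignore the labels of the non-root vertices. For a fixed tree, the change of variables from $(b_v)_{v\ge2}$ to $(f_v)_{v\ge2}$ has determinant one, so either set of coordinates may be used.

By \eqref{eq:volume},
\begin{equation}\label{eq:size}
Q_f(N=k)=p_k(f)/k.
\end{equation}
By \eqref{eq:llt}, the total mass of $Q_f$ is therefore bounded uniformly in $f$. By Proposition~\ref{prop:exact}, \emph{the probability measure $Q_0(\cdot\mid N=n)$ describes the optimal transport tree}, together with its supplies and the ordering of its potentials.

Let $q_k(x,f)$ be the density at $x$ of the root's position under $Q_f$, on the event $N=k$. Put
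\[
A_z(x,f)=\sum_{k\ge1}z^kq_k(x,f),\qquad \dot A_z=z\,\partial_zA_z.
\]

\begin{proposition}\label{prop:A}
As measures in the variable $f$,
\begin{equation}\label{eq:A}
A_z(x,\cdot)=\frac{\phi_z^+}{1-(1-x)\phi_z^+}+\frac{\phi_z^-}{1-x\phi_z^-}.
\end{equation}
\end{proposition}

\begin{proof}
Deleting a root at position $x$ leaves an unordered family of consistent trees. Those with positive total supply have their roots above $x$, and the others have their roots below $x$. The exponential formula gives the following identity of formal power series in $z$:
\begin{equation}\label{eq:rec}
A_z(x,\cdot)=z\rho\,\exp\Big(\ind_{\{f>0\}}\int_x^1A_z(y,\cdot)\dd y+\ind_{\{f<0\}}\int_0^xA_z(y,\cdot)\dd y\Big).
\end{equation}
This determines the coefficients $q_k$ recursively, so it is enough to check that \eqref{eq:A} is a solution.

The two terms of \eqref{eq:A} are supported on $f>0$ and on $f<0$, respectively. Integrating them, we see that the exponential in \eqref{eq:rec} is the inverse of $(1-(1-x)\phi_z^+)(1-x\phi_z^-)$. Over this common denominator, the numerator of \eqref{eq:A} is
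\[
\phi_z^+(1-x\phi_z^-)+\phi_z^-(1-(1-x)\phi_z^+)=\phi_z^++\phi_z^--\phi_z^+\phi_z^-.
\]
By \eqref{eq:WH}, this equals $z\rho$.
\end{proof}

Write $\kappa=\sqrt{1-z}$ and $G_z(f)=\sum_{k\ge1}z^kp_k(f)$. By \eqref{eq:llt}, as $z\uparrow1$,
\begin{equation}\label{eq:G}
\sigma\sqrt2\,\kappa\,G_z(f)\to1\quad\text{locally uniformly in }f.
\end{equation}
Note that $G_z(0)=Q_0[Nz^N]$. For $f>0$ define
\[
\alpha(x,f)=\E\big[J^+(f)(1-x)^{J^+(f)-1}\big],\qquad
\alpha(x,-f)=\E\big[J^-(f)\,x^{J^-(f)-1}\big].
\]
These are the densities of the minimum of $J^+(f)$ uniform variables and of the maximum of $J^-(f)$ uniform variables.

\begin{corollary}\label{cor:asymp}
For every $M<\infty$, as $z\uparrow1$ we have $\sigma\sqrt2\,\kappa\,\dot A_z\to\alpha$ in $L^\infty([0,1]\times[-M,M])$.
\end{corollary}

\begin{proof}
By symmetry it is enough to consider $f>0$. Differentiating the second identity in \eqref{eq:WH} gives $z\partial_z\phi_z^+=(G_z\ind_{\{f>0\}})(1-\phi_z^+)$. Thus, on the positive half-line,
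\[
\dot A_z(x,\cdot)=(G_z\ind_{\{f>0\}})\sum_{j\ge1}j(1-x)^{j-1}\big((\phi_z^+)^{j-1}-(\phi_z^+)^j\big).
\]
Put $H_0^+=0$. Since $\sum_jj\,\Prob(H_{j-1}^+\le M)<\infty$, the sum converges in total variation on $[0,M]$ as $z\uparrow1$, uniformly in $x$. The convolution of $\ind_{\{f>0\}}$ with $(\phi_1^+)^{j-1}-(\phi_1^+)^j$ is the function $\Prob(J^+(f)=j)$. Now apply \eqref{eq:G}.
\end{proof}

\subsection{Cutting at an edge}

Let $e$ be an edge of a consistent tree of total supply zero. Let $x_e>y_e$ be the positions of its endpoints, and let $f_e>0$ be the flow it carries. Let $N_e^+$ and $N_e^-$ be the sizes of the components of the upper and lower endpoints after $e$ is deleted.

\begin{lemma}\label{lem:edge}
For every measurable $g\ge0$,
\begin{multline*}
Q_0\Big[\sum_eg(x_e,y_e,f_e,N_e^+,N_e^-)\Big]\\
=\sum_{j,k\ge1}(j+k)\int_0^\infty\iint_{y<x}g(x,y,f,j,k)\,q_j(x,f)\,q_k(y,-f)\dd x\dd y\dd f.
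\end{multline*}
\end{lemma}

\begin{proof}
Let $n=j+k$. There are $\binom njjk$ choices for the label sets of the two components and the endpoints of $e$. Dividing by $(n-1)!$ leaves $n/((j-1)!(k-1)!)$. Parametrise the supplies by $f_e$ and by the supplies of the vertices other than the endpoints of $e$. This change of variables has determinant $\pm1$. The integrand of \eqref{eq:Q} then splits into that of $Q_{f_e}$, that of $Q_{-f_e}$, and the constraint $y_e<x_e$.
\end{proof}

\section{A decomposition into independent blocks}\label{sec:blocks}

\subsection{Buds and blocks}

Since $\rho$ is continuous and centred, we may fix $b_*,\ell,\rho_*>0$ such that $\rho\ge\rho_*$ on $[-b_*-\ell,-b_*+\ell]$. Put $\nu=\ell\rho_*/4$, fix any $\eps\in(0,\nu/4]$, and define two sets of types:
\[
U=(1-\eps,1)\times(b_*,b_*+\ell),\qquad V=(1-2\eps,1-\eps)\times(0,\ell).
\]
Restrict the measure $\int Q_f\dd f$ to trees whose root has type in $U$. Its total mass $Y$ is finite by \eqref{eq:size} and \eqref{eq:llt}, and positive by Corollary~\ref{cor:asymp}. Let $\bP$ be the normalised measure.

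Call a non-root vertex $w$ \emph{eligible} if its type is in $V$, it has exactly one child, and that child has type in $U$. The supply $b_w$ is then $f_w$ minus the flow of the child, so $\rho(b_w)\ge\rho_*$. Let $\delta\in(0,\rho_*)$ be a constant, to be fixed in Proposition~\ref{prop:pattern}. Independently, declare each eligible vertex $w$ to be a \emph{bud} with probability $\delta/\rho(b_w)$. All other vertices are \emph{ordinary}.

Delete the edge from each bud to its child. The resulting components are the \emph{blocks}. A block records its rooted tree, the types of its vertices, and which of its leaves are buds. From these data one can read off the supply and the eligibility of every ordinary vertex. We write $s$ for the number of vertices of a block, including buds, and $\xi$ for its number of buds.

Define a measure $\beta_f$ on blocks whose root has flow $f$. Its density is taken with respect to Lebesgue measure on the root's position and the other vertices' types. On a given labelled rooted tree, with a given set of non-root leaves as buds, the density is
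\begin{equation}\label{eq:beta}
\frac{(\delta Y)^\xi}{(s-1)!}\,\ind_{\{\text{consistent, all buds have type in }V\}}
\prod_{v\text{ ordinary}}\rho(b_v)\prod_{\substack{v\text{ ordinary}\\\text{and eligible}}}\Big(1-\frac\delta{\rho(b_v)}\Big).
\end{equation}

\begin{lemma}\label{lem:branch}
The image of $Q_f$ under the map giving the root's block is $\beta_f$. Given this block, the subtrees attached to its buds are independent with law $\bP$.
\end{lemma}

\begin{proof}
Use the type coordinates in \eqref{eq:Q}. A bud $w$ contributes the factor $\rho(b_w)\cdot\delta/\rho(b_w)=\delta$, which does not depend on the type of its child. The edge to that child is automatically consistent, by the choice of $U$ and $V$. Every other factor involves only the root's block or only one subtree.

If the subtrees have sizes $k_1,\dots,k_\xi$ and the whole tree has size $k$, the number of ways to distribute the labels and choose the subtree roots is $(k-1)!/((s-1)!\prod_i(k_i-1)!)$. The measure therefore factorises, and each subtree contributes a factor $Y\bP$.
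\end{proof}

Order the buds of each block by position. Under $\bP$, the blocks then form an almost surely finite Galton--Watson plane tree with offspring variable $\xi$. Let $\beta$ be the common law of its blocks. It satisfies $\beta\le Y^{-1}\int_{b_*}^{b_*+\ell}\beta_f\dd f$.

\subsection{Large blocks have many buds}

\begin{proposition}\label{prop:pattern}
One can choose $\delta$ so that, for some $c_0>0$,
\[
\beta_f(s\ge L,\ \xi\le c_0s)\le Ce^{-cL}\qquad\text{for all }f\in\R\text{ and }L\ge1.
\]
\end{proposition}

\begin{proof}
Fix $f$ and $k$. Let $\mu_j$ be the $\beta_f$-measure of the blocks with $k$ ordinary vertices and $j$ buds. We may give the ordinary vertices the labels $1,\dots,k$, provided that we replace $1/(s-1)!$ in \eqref{eq:beta} by $1/((k-1)!\,j!)$.

Call an ordinary vertex $v$ \emph{good} if $x_v<1-2\eps$ and $b_v\in[-b_*,-b_*+\ell]$. Let $\mu_j'$ be the contribution to $\mu_j$ of the blocks with fewer than $\nu k$ good vertices.

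We first bound $\mu_j'$. In a block counted by $\mu_j'$, either fewer than $2\nu k$ non-root ordinary vertices have supply in $[-b_*,-b_*+\ell]$, or more than $\nu k$ ordinary vertices have position at least $1-2\eps$. There are $k^j$ choices for the parents of the buds, and their types range over a set of volume $(\eps\ell)^j$. Fix these data. In \eqref{eq:beta}, discard the last product and the consistency of the edges ending at buds, and bound the root's factor by $\|\rho\|_\infty$.

The ordinary vertices must still form a consistent tree, for the supplies obtained by adding the flow of each bud to the supply of its parent. For almost every $(b_2,\dots,b_k)$ we can apply \eqref{eq:volume}, and the remark after it, to these modified supplies. Integrating over $(b_2,\dots,b_k)$ and summing over $j$ gives
\[
\sum_j\mu_j'\le\|\rho\|_\infty\,e^{\delta Y\eps\ell k}\Big(\Prob\big(\mathrm{Bin}(k-1,4\nu)<2\nu k\big)+\Prob\big(\mathrm{Bin}(k,2\eps)>\nu k\big)\Big).
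\]
Both probabilities decay exponentially in $k$, since $2\eps\le\nu/2$. Neither they nor $Y$ depend on $\delta$. We may therefore fix $\delta$ so small that
\begin{equation}\label{eq:poor}
\sum_j\mu_j'\le Ce^{-ck}.
\end{equation}

Next, attach a new bud, of any type in $V$, to a good vertex $v$, and keep all existing types unchanged. The new edge is consistent. The supply of $v$ falls by less than $\ell$, so it stays in the interval where $\rho\ge\rho_*$. No other supply changes. No eligibility changes either, because $x_v<1-2\eps$. Giving the new bud the last label, we obtain
\[
(j+1)\mu_{j+1}\ge2\lambda k\,(\mu_j-\mu_j'),\qquad\text{where }\lambda=\frac{\nu\,\delta Y\eps\ell\,\rho_*}{2\|\rho\|_\infty}.
\]
Hence $\mu_j\le\mu_j'+\mu_{j+1}/2$ whenever $j+1\le\lambda k$.

By Lemma~\ref{lem:branch}, every $\mu_j$ is at most the total mass of $Q_f$, which is uniformly bounded. Iterating the last inequality up to $\lfloor\lambda k\rfloor$ and using \eqref{eq:poor} gives $\sum_{j\le\lambda k/2}\mu_j\le Ce^{-ck}$. If $c_0$ is small, then $\xi\le c_0s$ implies $\xi\le\lambda k/2$ and $k\ge s/2$. Summing over $k\ge L/2$ completes the proof.
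\end{proof}

Put $Z=s\,\ind_{\{\xi\le c_0s\}}$. The proposition shows that
\begin{equation}\label{eq:sxi}
s\le\xi/c_0+Z,\qquad\text{and $Z$ has an exponential moment under both $\beta$ and $\beta_0$}.
\end{equation}

\subsection{The offspring distribution}

Let $\chi=\chi(z)=\bE[z^N]$ be the generating function of the size under $\bP$. For a function $\psi\ge0$ of a block, put
\[
\langle\psi\rangle=\beta[\psi\,z^s\chi^\xi],\qquad
\langle\psi\rangle_0=\beta_0[\psi\,z^s\chi^\xi],\qquad
r=\langle\xi\rangle/\chi,\qquad r_0=\langle\xi\rangle_0/\chi.
\]
Write $\bar s=\beta[s]$, and let $\varsigma^2$ be the variance of $\xi$ under $\beta$.

\begin{proposition}\label{prop:moments}
We have $\beta[\xi]=1$, $0<\varsigma^2<\infty$ and $\beta[s^2]<\infty$. Also $\beta_0[s]<\infty$ and $0<\beta_0[\xi]<\infty$. As $z\uparrow1$,
\begin{equation}\label{eq:r}
1-\chi\sim\kappa\sqrt{2\bar s}/\varsigma,\qquad 1-r\sim\kappa\,\varsigma\sqrt{2\bar s}.
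\end{equation}
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:asymp}, $z\chi'(z)=Y^{-1}\iint_U\dot A_z$ is asymptotic to a positive multiple of $1/\kappa$. Thus $\bE[N]=\infty$, and $1-\chi$ is asymptotic to a positive multiple of $\kappa$.

The tree of blocks is finite, so $\beta[\xi]\le1$ and $\xi$ is not almost surely equal to one. Then \eqref{eq:sxi} gives $\bar s<\infty$. If $\beta[\xi]<1$, we would have $\bE[N]=\bar s/(1-\beta[\xi])<\infty$. Hence $\beta[\xi]=1$ and $\varsigma>0$.

The branching property gives $\chi=\beta[z^s\chi^\xi]$, so
\[
\beta[\chi^\xi]-\chi=\beta[(1-z^s)\chi^\xi]\sim\bar s\,\kappa^2.
\]
The left side divided by $(1-\chi)^2$ increases to $\varsigma^2/2$, whether or not this is finite. It follows that $\varsigma<\infty$ and that the first relation in \eqref{eq:r} holds. By \eqref{eq:sxi}, $\beta[s^2]<\infty$. The second relation follows from
\[
1-r=\beta[\xi(1-\chi^{\xi-1})]+\beta[\xi\chi^{\xi-1}(1-z^s)]=(1+o(1))\,\varsigma^2(1-\chi)+O(\kappa^2).
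\]

Finally, $G_z(0)=Q_0[Nz^N]=\langle s\rangle_0+r_0\,z\chi'(z)$. By \eqref{eq:G}, $r_0$ stays bounded as $z\uparrow1$. Hence $\beta_0[\xi]<\infty$, and $\beta_0[s]<\infty$ by \eqref{eq:sxi}. Since $G_z(0)\to\infty$, we must have $\beta_0[\xi]>0$.
\end{proof}

Under $\bP$ the size $N$ takes more than one value, and every tree has positive conditional probability of containing no bud. Thus $(\xi,s)$ takes two distinct values with $\xi=0$, as well as a value with $\xi>0$. Its law under $\beta$ is therefore not supported on an affine line.

\section{Convergence of the optimal transport tree}\label{sec:conv}

For a bud $w$, let $h(w)$ be one plus its distance from the root of its block. Note that $h(w)\le s$. Define
\[
m=\beta\Big[\sum_{\text{buds }w}h(w)\Big]\in[1,\infty),\qquad\gamma_0=\frac m{\varsigma\sqrt{\bar s}}.
\]
This section proves Theorem~\ref{thm:main} with $\gamma_0$ in place of $\gamma$.

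\subsection{Conditioning on the number of vertices}

\begin{lemma}\label{lem:cond}
Consider $j\ge1$ independent trees with law $\bP$, of sizes $N_1,\dots,N_j$.
\begin{itemize}
\item[\textup{(i)}] For all $j$ and $n$, we have $\Prob(N_1+\dots+N_j=n)\le Cjn^{-3/2}$.
\item[\textup{(ii)}] Fix $j$, a number $\eta>0$ and a $\beta$-integrable function $\psi$. Then
\[
\Prob\Big(N_1+\dots+N_j=n,\ \Big|\sum_{\text{blocks}}\psi-\frac{n\beta[\psi]}{\bar s}\Big|>\eta n\Big)=o(n^{-3/2}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take an i.i.d.\ sequence of blocks with law $\beta$, and put $X_k=\sum_{i\le k}(\xi_i-1,s_i)$. By the cycle lemma \cite[Section 6.1]{Pitman}, each of the two probabilities has the form
\begin{equation}\label{eq:cycle}
\sum_{k\le n}\frac jk\,\Prob\big(X_k=(-j,n),\ E_k\big).
\end{equation}
Here $E_k$ is the sure event in (i), and in (ii) it is the deviation event for the first $k$ blocks.

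For $k\ge2$, split the $k$ blocks into two halves. If an event $E$ depends on only one half, applying \eqref{eq:esseen} to the other half gives
\begin{equation}\label{eq:half}
\Prob(X_k=(-j,n),\ E)\le C\,\Prob(E)/k.
\end{equation}
Put $a_k=|n-k\bar s|$. If $X_k=(-j,n)$, then in one of the halves $\sum s_i$ differs from its mean by at least $a_k/2$. By Chebyshev's inequality and \eqref{eq:half},
\[
\Prob(X_k=(-j,n))\le C\min(k^{-1},a_k^{-2}).
\]
This bound also holds for $k=1$.

Fix $L\ge1$. The terms of \eqref{eq:cycle} with $k\le n/(2\bar s)$ contribute $O(jn^{-2}\log(2n))$. The other terms with $a_k>L\sqrt n$ contribute $O(jL^{-1}n^{-3/2})$. There remain $O(L\sqrt n)$ terms, each of size $O(jn^{-2})$. Taking $L=1$ proves (i).

For (ii), the remaining terms have $k=n/\bar s+O(L\sqrt n)$. For large $n$, the event $E_k$ then forces the sum of $\psi$ over one half to differ from its mean by at least $\eta n/4$. By \eqref{eq:half} and the weak law of large numbers, these terms are uniformly $o(n^{-2})$. Let $n\to\infty$ and then $L\to\infty$.
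\end{proof}

\subsection{The tree of blocks}

\begin{proposition}\label{prop:GW}
Let $n\to\infty$ along a sequence on which $n^{3/2}\,\bP(N=n)$ is bounded away from zero. Under $\bP(\cdot\mid N=n)$, the tree with distances divided by $\sqrt n$ and with its uniform measure converges in distribution to $\gamma_0\CRT$ in the GHP topology.
\end{proposition}

\begin{proof}
All estimates in this proof hold in probability under the conditioned law. Let $u_1,\dots,u_K$ be the blocks in depth-first order. Apply Lemma~\ref{lem:cond}(ii) to the functions $1$, $\ind_{\{\xi=i\}}$, $\xi^2$ and $s^2\ind_{\{s>L\}}$. We find that $K/n\to1/\bar s$, that the empirical distribution of $\xi$ converges together with its second moment, and that
\begin{equation}\label{eq:maxs}
\sum_is(u_i)^2=O(n),\qquad\max_is(u_i)=o(\sqrt n).
\end{equation}
Given the set of blocks, all orderings that encode a plane tree are equally likely. The tree of blocks is therefore uniform among plane trees with its out-degrees, and Theorem~\ref{thm:BM} applies conditionally. In particular,
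\begin{equation}\label{eq:luk}
\max_u|u|=O(\sqrt n),\qquad\max_u\big|\Lambda(u)-\tfrac12\varsigma^2|u|\big|=o(\sqrt n).
\end{equation}

\emph{Sums along ancestral lines.} Let $g\ge0$ be a function of a block together with one of its buds. Suppose that $\beta[\sum_{\text{buds}}e^{\vartheta g}]<\infty$ for some $\vartheta>0$. Put $\bar g=\beta[\sum_{\text{buds}}g]$. Let $g[u]$ be the sum of $g$ over the buds on the ancestral line of the block $u$.

Since $\beta[\xi]=1$, summing over buds under $\beta$ defines a probability law for $g$, with mean $\bar g$. Fix $\eta>0$ and $L<\infty$. Under the unconditioned law, consider the expected number of blocks $u$ with $|u|=i$ and $|g[u]-\bar gi|>\eta\sqrt n$. It equals the probability of the same deviation for a sum of $i$ independent variables with that law. For $i\le L\sqrt n$, Chernoff's bound makes it at most $Ce^{-c\sqrt n}$. The conditioning event has only polynomially small probability, so \eqref{eq:luk} gives
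\begin{equation}\label{eq:line}
\max_u\big|g[u]-\bar g\,|u|\big|=o(\sqrt n).
\end{equation}

\emph{Distances.} The depth of the root of the block $u$ in the original tree is $h[u]$. We claim that \eqref{eq:line} also holds for $g=h$, although $h$ need not have an exponential moment. Fix $L\ge1$. By \eqref{eq:sxi} and the Cauchy--Schwarz inequality, \eqref{eq:line} applies to each of
\[
g_1=h\,\ind_{\{\xi\le L\}},\qquad g_2=Z\,\ind_{\{\xi>L\}},\qquad
g_3=\#\{\text{later buds of the block}\}\,\ind_{\{\xi\le L\}}.
\]
The difference $\Lambda(u)-g_3[u]$ counts the children to the right of the ancestral line of $u$ whose parent has $\xi>L$. By \eqref{eq:luk} and \eqref{eq:line}, it equals $\frac12\beta[\xi(\xi-1)\ind_{\{\xi>L\}}]\,|u|+o(\sqrt n)$, uniformly in $u$. Reflecting the plane tree preserves its conditioned law, so the same estimate holds on the left. Adding the two gives
\[
\sum_{\text{strict ancestors of }u}(\xi-1)\ind_{\{\xi>L\}}=\beta[\xi(\xi-1)\ind_{\{\xi>L\}}]\,|u|+o(\sqrt n).
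\]
When $\xi>L$, we have $h\le s\le2(\xi-1)/c_0+Z$. Hence, uniformly in $u$,
\[
0\le h[u]-g_1[u]\le\Big(\frac2{c_0}\beta[\xi(\xi-1)\ind_{\{\xi>L\}}]+\bar g_2\Big)|u|+o(\sqrt n).
\]
As $L\to\infty$, the coefficient of $|u|$ tends to zero and $\bar g_1\to m$. This proves the claim.

The most recent common ancestor of two vertices lies in the most recent common ancestor of their blocks. By the claim and \eqref{eq:maxs}, the distance between any two vertices is therefore $m$ times the distance between their blocks, up to a uniform error $o(\sqrt n)$.

\emph{Mass.} By the cycle lemma, $(u_1,\dots,u_K)$ can be realised as a cyclic shift of a uniformly random ordering of the blocks. For a uniform ordering, each partial sum of the sizes has variance at most $\sum_is(u_i)^2=O(n)$. Partial sums are monotone, so they are uniformly within $o(n)$ of their means. This property is preserved by cyclic shifts. Thus
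\[
\max_{i\le K}\Big|\sum_{j\le i}s(u_j)-\frac{in}K\Big|=o(n).
\]

List the vertices as $v_1,\dots,v_n$, block by block in depth-first order. Then $v_{\lceil nt\rceil}$ lies in a block of index $Kt+o(K)$, uniformly in $t$. For $i\le j$, the distance between $u_i$ and $u_j$ differs from $|u_i|+|u_j|-2\min_{i\le l\le j}|u_l|$ by at most two. Theorem~\ref{thm:BM} and $K/n\to1/\bar s$ now show that $n^{-1/2}d(v_{\lceil nt\rceil},v_{\lceil nt'\rceil})$ converges in distribution to $\gamma_0d_{\mathbf e}(t,t')$ for the uniform norm. The criterion of Section~\ref{sec:ghp} completes the proof.
\end{proof}

\subsection{The block of the root}

\begin{proposition}\label{prop:root}
We have $T^n\convdist\gamma_0\CRT$. Moreover, let $\psi$ be a real-valued, $\beta$-integrable function of a block. Under $Q_0(\cdot\mid N=n)$,
\begin{equation}\label{eq:lln}
\frac1n\sum_{\text{blocks}}\psi\to\frac{\beta[\psi]}{\bar s}\quad\text{in probability}.
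\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:size}, $Q_0(N=n)$ has order $n^{-3/2}$. Let $s_0$ and $\xi_0$ refer to the block of the root. Let $N_1,\dots,N_{\xi_0}$ be the sizes of the subtrees attached to it.

First, $Q_0(N=n,\ s_0>n/2)$ is exponentially small in $n$. If $\xi_0\le c_0s_0$, this follows from Proposition~\ref{prop:pattern}. Otherwise, more than $c_0n/2$ independent copies of $N$ have sum at most $n$. This is exponentially unlikely because $\bE[N]=\infty$.

On $\{s_0\le n/2\}$, Lemma~\ref{lem:cond}(i) shows that the conditioned law of the root's block is bounded by the finite measure $C\xi\dd\beta_0$. Hence $s_0$, and the value of $\psi$ on this block, are tight. Lemma~\ref{lem:cond}(ii) now gives \eqref{eq:lln}.

If $s_0\le L$, the largest subtree has at least $(n-L)/L$ vertices. Condition on the other subtrees and apply Lemma~\ref{lem:cond}(i) with $j=1$. With $N_1',N_2',\dots$ denoting independent copies of $N$ under $\bP$, we get for $n\ge 2L$
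\[
Q_0\Big(N=n,\ s_0\le L,\ n-\max_iN_i>L'\Big)\le C_L\,n^{-3/2}\,\Prob(N_1'+\dots+N_L'>L'-L).
\]
Thus $n-\max_iN_i$ is tight. In particular, after rescaling, the GHP distance between the tree and its largest subtree tends to zero in probability.

Let $\varphi$ be a bounded Lipschitz function on the GHP space with $\E[\varphi(\gamma_0\CRT)]=0$. Proposition~\ref{prop:GW} implies that
\[
\bE[\varphi(\text{rescaled tree});\ N=n]=o(n^{-3/2}).
\]
Indeed, this is trivial along any subsequence on which $n^{3/2}\bP(N=n)\to0$. Apply this estimate to the subtree with at least $n-L'$ vertices, conditionally on the rest of the tree, and then let $L'\to\infty$. We obtain $\E[\varphi(T^n)]\to0$.
\end{proof}

\section{The limiting constants}\label{sec:const}

Summing over the generations of the tree of blocks, Lemma~\ref{lem:branch} gives, for $\psi\ge0$,
\begin{equation}\label{eq:additive}
Q_0\Big[z^N\sum_{\text{blocks}}\psi\Big]=\langle\psi\rangle_0+\frac{r_0\langle\psi\rangle}{1-r}.
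\end{equation}
The case $\psi=s$ shows that $G_z(0)\sim\beta_0[\xi]\,\bar s/(1-r)$. Consequently, whenever $0\le\psi\le Cs$,
\begin{equation}\label{eq:abel}
\frac{\beta[\psi]}{\bar s}=\lim_{z\uparrow1}\ \frac1{G_z(0)}\,Q_0\Big[z^N\sum_{\text{blocks}}\psi\Big].
\end{equation}

\subsection{The distance constant}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:root}, it remains to show that $\gamma_0=\gamma$. Fix $M>b_*+\ell$. Let $d_M$ be the tree distance that counts only edges carrying flow at most $M$. Every edge between two blocks is counted. We compute the asymptotics of
\[
\Phi(z)=Q_0\Big[z^N\sum_vd_M(\text{root},v)\Big]
\]
in two ways.

The measure $Q_0$ is invariant under relabelling, so the root is uniform given the unrooted tree. An edge $e$ with $f_e\le M$ therefore contributes $2N_e^+N_e^-/N$ on average. By Lemma~\ref{lem:edge} and Corollary~\ref{cor:asymp},
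\[
\Phi(z)=2\int_0^M\iint_{y<x}\dot A_z(x,f)\,\dot A_z(y,-f)\dd x\dd y\dd f\sim\frac{I_M}{\sigma^2\kappa^2},
\]
where
\[
I_M=\int_0^M\iint_{y<x}\alpha(x,f)\,\alpha(y,-f)\dd x\dd y\dd f
=\int_0^M\E\left[\binom{J^+(f)+J^-(f)}{J^+(f)}^{-1}\right]\dd f.
\]
The last equality holds because $j$ given uniform variables all exceed $k$ others with probability $\binom{j+k}j^{-1}$. By \eqref{eq:G},
\begin{equation}\label{eq:way1}
\Phi(z)/G_z(0)\sim\sqrt2\,I_M/(\sigma\kappa).
\end{equation}

For the second computation, let $o$ denote the root of a block, and put
\[
D=\sum_{\text{buds }w}(1+d_M(o,w)),\qquad D'=\sum_{v\text{ in the block}}d_M(o,v).
\]
Both are at most $s^2$. Split the path from the root to $v$ into its parts in the first block, in the intermediate blocks and in the last block. Summing over the number of blocks gives
\[
\Phi(z)=\langle D'\rangle_0+\frac{r_0\langle D'\rangle}{1-r}+\frac{\langle D\rangle_0\,\langle s\rangle}{\chi\,(1-r)}+\frac{r_0\langle D\rangle\langle s\rangle}{\chi\,(1-r)^2}.
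\]
The quantity $(1-\chi)\xi\chi^\xi$ is at most one and tends to zero as $z\uparrow1$. Dominated convergence, $\beta_0[\xi]<\infty$ and \eqref{eq:sxi} therefore give $\langle s^2\rangle_0=o(1/\kappa)$. So the first three terms are $o(\kappa^{-2})$, and by \eqref{eq:r},
\begin{equation}\label{eq:way2}
\frac{\Phi(z)}{G_z(0)}\sim\frac{\beta[D]}{1-r}\sim\frac{\beta[D]}{\kappa\,\varsigma\sqrt{2\bar s}}.
\end{equation}
Comparing \eqref{eq:way1} with \eqref{eq:way2} gives $\beta[D]/(\varsigma\sqrt{\bar s})=2I_M/\sigma$. As $M\to\infty$, we have $\beta[D]\uparrow m$. Hence $\gamma=\gamma_0\in(0,\infty)$.
\end{proof}

\subsection{The optimal cost}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
We work under $Q_0(\cdot\mid N=n)$. By \eqref{eq:llt},
\begin{equation}\label{eq:b2}
\E[b_v^2]\le\sigma^2\|p_{n-1}\|_\infty/p_n(0)\le C.
\end{equation}
Fix $t\in(0,1)$. Flow only runs downwards, so the total flow across level $t$ is
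\[
\Sigma(t)=\sum_{v:\,x_v>t}b_v=\sum_ef_e\,\ind_{\{y_e\le t<x_e\}}.
\]
Carry out the block construction with $2\eps<1-t$. Then no edge between blocks crosses level $t$. Hence $\Sigma(t)=\sum_{\text{blocks}}\psi$, where $\psi$ is the flow across level $t$ within a block. Let $\psi_M\le Ms$ be the part of $\psi$ that comes from edges with $f_e\le M$.

By Lemma~\ref{lem:edge},
\[
Q_0\Big[z^N\sum_{\text{blocks}}\psi_M\Big]=\int_0^Mf\int_t^1\!\int_0^t\Big(A_z(x,f)\dot A_z(y,-f)+\dot A_z(x,f)A_z(y,-f)\Big)\dd y\dd x\dd f.
\]
For $f>0$, Proposition~\ref{prop:A} and the definition of $\alpha$ give
\[
\Big(\int_t^1A_1(x,f)\dd x\Big)\dd f=\sum_{j\ge1}\frac{(1-t)^j}j\,\Prob(H_j^+\in\mathrm df),\qquad
\int_0^t\alpha(y,-f)\dd y=\E\big[t^{J^-(f)}\big].
\]
The second term is handled by the mirror-image identities. Apply \eqref{eq:abel}, \eqref{eq:G} and Corollary~\ref{cor:asymp}, and then let $M\to\infty$. We obtain $\beta[\psi]/\bar s=\theta(t)$, where
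\begin{equation}\label{eq:theta}
\theta(t)=\sum_{j\ge1}\frac1j\,\E\Big[H_j^+(1-t)^j\,t^{J^-(H_j^+)}+H_j^-\,t^j(1-t)^{J^+(H_j^-)}\Big].
\end{equation}
By \eqref{eq:b2} we have $\E[\Sigma(t)]\le Cn$. So \eqref{eq:lln} and Fatou's lemma bound $\beta[\psi_M]$ uniformly in $M$. Thus $\psi$ is $\beta$-integrable, and \eqref{eq:lln} gives $\Sigma(t)/n\to\theta(t)$ in probability.

Let $\Sigma_k$ be the total supply of the $n-k$ highest vertices, so that $\Sigma_0=\Sigma_n=0$. By the Cauchy--Schwarz inequality, $(\Sigma_k-\Sigma_{k'})^2\le|k-k'|\sum_vb_v^2$. In particular,
\begin{equation}\label{eq:Sigma}
\E[\Sigma_k^2]\le Cn\min(k,n-k).
\end{equation}
The number of positions below $t$ is $\mathrm{Bin}(n,t)$. It follows that $\Sigma_{\lceil nt\rceil}/n\to\theta(t)$ in probability, and hence in $L^1$ by \eqref{eq:Sigma}.

The cost of a tree edge is the difference between the potentials of its endpoints. Therefore $W_n=\sum_{k<n}\Delta_k\Sigma_k$. By Proposition~\ref{prop:exact}, given the supplies, the tree and the ordering, $W_n$ has mean and variance
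\[
\sum_{k=1}^{n-1}\frac{\Sigma_k}{k(n-k)}\qquad\text{and}\qquad\sum_{k=1}^{n-1}\frac{\Sigma_k^2}{k^2(n-k)^2}.
\]
By \eqref{eq:Sigma}, the variance has expectation $O(n^{-1}\log n)$. Write the mean as an integral over $t$, with $k=\lceil nt\rceil$. By \eqref{eq:Sigma} again, the $L^1$ norm of the integrand is at most $C(t(1-t))^{-1/2}$. Dominated convergence gives
\[
W_n\to\int_0^1\frac{\theta(t)}{t(1-t)}\dd t<\infty\qquad\text{in }L^1.
\]
Integrating \eqref{eq:theta} term by term shows that this limit is $\omega$.
\end{proof}

\subsection{Laplace supplies}\label{sec:laplace}

Let $\rho(b)=\frac12e^{-|b|}$, so that $\sigma=\sqrt2$. By lack of memory, $(H_j^+)$ and $(H_j^-)$ are Poisson processes of rate one. Hence, for $f>0$,
\[
\E\big[x^{J^\pm(f)}\big]=xe^{-(1-x)f},\qquad\alpha(x,f)=\big(1+(1-x)f\big)e^{-xf}.
\]
It follows that
\[
\gamma=\sqrt2\int_0^1\!\int_0^\infty x\big(1+(1-x)f\big)e^{-f}\dd f\dd x=\sqrt2\int_0^1x(2-x)\dd x=\frac{2\sqrt2}3.
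\]
The first half of \eqref{eq:theta} equals
\[
\int_0^\infty(e^{-tf}-e^{-f})\,te^{-(1-t)f}\dd f=\frac{t(1-t)}{2-t},
\]
and the second half is obtained by replacing $t$ with $1-t$. Therefore
\[
\omega=\int_0^1\Big(\frac1{2-t}+\frac1{1+t}\Big)\dd t=2\log2.
\]

\end{document}
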